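\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, twoside=false, vmargin={2cm,3cm}, includehead]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\N}{{\mathbb N}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CV}{{\mathcal V}}
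\newcommand{\bx}{{\mathbf x}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\begin{document}

\title[An Oppenheim theorem for norm forms]{An Oppenheim theorem for linear combinations of norm forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an indefinite real linear combination of norm forms of arbitrary degrees takes a dense set of values at integer points, unless it is proportional to a rational polynomial. Two norm forms suffice, so in degree $d$ only $2d$ variables are needed. For $d=2$ this is a case of Margulis's theorem. We also determine exactly when a system of such combinations with algebraic coefficients has dense values. Both results follow from a version of Kronecker's theorem in which every integer is a product of a prescribed number of split primes. The main tool is a bound for two-point correlations twisted by a linear phase, which we prove by counting walks in a divisibility graph.
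\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a non-degenerate indefinite real quadratic form in $n\geq 3$ variables that is not proportional to a rational form. The Oppenheim conjecture, proved by Margulis \cite{Ma89}, states that $F(\Z^n)$ is dense in $\R$. A basic example is
$$
x_1^2+x_2^2-\alpha\,(y_1^2+y_2^2), \qquad \alpha>0 \text{ irrational}.
$$
It is a long-standing problem to find analogues for forms of higher degree in few variables. The example above has an evident counterpart in every degree $d$, namely
\begin{equation}\label{E:two}
N_1(\bx)-\alpha\, N_2(\by), \qquad \bx,\by\in \Z^d,
\end{equation}
where $N_1,N_2$ are norm forms of number fields of degree $d$. Neither of the two standard methods applies to \eqref{E:two} when $d\geq 3$. Homogeneous dynamics, which also handles determinant forms \cite{KO26}, relies on unipotent symmetries, whereas the connected symmetry group of \eqref{E:two} is a torus. The circle method and its Davenport--Heilbronn variant \cite{DH46} need more than $2d$ variables even with square root cancellation. For instance, the theorem of Birch, Davenport, and Lewis \cite{BDL62} on equations with two norm forms has $2d+1$ variables.

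We show that \eqref{E:two} has dense values for all number fields and all irrational $\alpha>0$. In fact, the statement of the Oppenheim conjecture holds for every linear combination of norm forms (Theorem~\ref{T:one}).

For systems of forms, the problem is open already in degree two; see \cite[Conjecture~13]{Go04} for the case of pairs. Cook \cite{Co74} treated pairs of diagonal quadratic forms with algebraic coefficients in nine variables, and M\"uller \cite{Mu05} treated systems of $R$ quadratic forms in more than $8R$ variables. In Theorem~\ref{T:system} we give a necessary and sufficient condition for the density of the values of $R$ linear combinations of norm forms with algebraic coefficients. It applies with as few as $R+1$ norm forms, which in degree two means $2R+2$ variables.

The difficulty is that norms are sparse. Correlations of bounded multiplicative functions along two Beatty sequences were evaluated in \cite{CHRST, TW23}, but with an error $o(1)$, and this says nothing about sets of density zero. Moreover, a system calls for a correlation of order higher than two. We deal with the second point by imposing the inequalities one at a time. At each step we multiply a partial solution by a small prime, which preserves the earlier inequalities up to a controlled loss, and we use a second moment estimate on a Bohr set to choose this prime so that one more inequality holds. The zero frequency of the Bohr set is handled by the method of Matom\"aki and Radziwi{\l}{\l} \cite{MR16}. The other frequencies lead to two-point correlations twisted by a linear phase. For these we save more than any fixed power of the logarithm (Theorem~\ref{T:twisted}), and this overcomes the sparsity.

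Here are three special cases of our results.

\smallskip

$\bullet$ If $N(\bx)=x_1^3+2x_2^3+4x_3^3-6x_1x_2x_3$ and $\alpha$ is irrational, then the numbers $N(\bx)-\alpha N(\by)$, $\bx,\by\in\Z^3$, are dense in $\R$.

\smallskip

$\bullet$ The values on $\Z^6$ of the pair of forms
$$
x_1^2+x_2^2-\sqrt2\,(x_5^2+x_6^2), \qquad x_3^2+x_4^2-\sqrt3\,(x_5^2+x_6^2)
$$
are dense in $\R^2$.

\smallskip

$\bullet$ There is an absolute constant $k_0$ such that, for every $k\geq k_0$ and every irrational $\alpha>0$, both $n$ and $\lfloor \alpha n\rfloor$ have exactly $k$ prime factors for infinitely many $n$.

\smallskip

Section~\ref{S:results} contains the full statements and some questions that we leave open.

\section{Main results}\label{S:results}
\subsection{Definitions and notation}
For a Galois number field $M$, let $\P_M$ be the set of primes that split completely in $M$. Thus $\P_\Q$ is the set of all primes.

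\begin{definition}
A \emph{norm form} of degree $d$ is a polynomial
$$
N(\bx)=N_{K/\Q}(x_1e_1+\cdots+x_de_d),
$$
where $K$ is a number field and $e_1,\ldots,e_d$ is a basis of $K$ over $\Q$. A \emph{linear combination} of the norm forms $N_1,\ldots,N_r$ is a polynomial $\alpha_1N_1(\bx_1)+\cdots+\alpha_rN_r(\bx_r)$ with real $\alpha_i$ and disjoint sets of variables $\bx_i$. The fields and their degrees may differ. We write $n$ for the total number of variables.
\end{definition}

\begin{definition}\label{D:good}
A number $X\geq 3$ is a \emph{good scale} for $\theta\in \R^r$ if
$$
|h\cdot \theta|\geq X^{-1/2} \quad \text{for all } h\in \Z^r \text{ with } 0<|h|\leq \exp(\sqrt{\log X}).
$$
\end{definition}

\begin{remarks}
$\bullet$ If $|h\cdot\theta|\gg |h|^{-D}$ for some $D$ and all non-zero $h\in\Z^r$, then every large $X$ is a good scale. This holds for almost every $\theta$. By Liouville's inequality, it also holds when $\theta_1,\ldots,\theta_r$ are algebraic and linearly independent over $\Q$.

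$\bullet$ If $r=2$ and $\theta_1/\theta_2$ is irrational, then there are arbitrarily large good scales. Indeed, let $q$ be the denominator of a convergent of $\theta_1/\theta_2$. Then $\norm{h_1\theta_1/\theta_2}\geq 1/(2q)$ for $0<|h_1|\leq q/2$, so $X=q^3$ is a good scale when $q$ is large.
\end{remarks}

\subsection{Kronecker's theorem with products of split primes}
All our density statements come from the next result.

\begin{theorem}\label{T:main}
For every $r\in\N$ there is $c=c(r)>0$ with the following property. Let $M$ be a Galois number field, $\theta\in(0,\infty)^r$, and $\gamma\in\R^r$. Let $X$ be a good scale for $\theta$ that is large enough in terms of $M,\theta,\gamma$, and let $k$ be an integer with $1/c\leq k\leq (\log X)^c$. Then there exist $t\in [X,2X]$ and integers $a_1,\ldots,a_r$, each a product of exactly $k$ distinct primes of $\P_M$, such that
$$
|t\theta_i-a_i-\gamma_i|\leq (\log X)^{-ck}, \qquad i=1,\ldots,r.
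$$
\end{theorem}

\begin{remarks}
$\bullet$ The proof shows that the set of such $t$ has measure $X^{1-o(1)}$.

$\bullet$ Suppose that $\theta=(1,\alpha_2,\ldots,\alpha_r)$ has positive coordinates and arbitrarily large good scales, and fix $k\geq 1/c$. The choice $\gamma=(0,\frac12,\ldots,\frac12)$ gives infinitely many integers $m$ such that each of $m,\lfloor\alpha_2m\rfloor,\ldots,\lfloor\alpha_rm\rfloor$ is a product of $k$ distinct primes of $\P_M$.
\end{remarks}

\subsection{Values of norm forms}
For a single inequality, no Diophantine condition is needed.

\begin{theorem}\label{T:one}
Let $F$ be a linear combination of norm forms that takes both signs on $\R^n$ and is not proportional to a polynomial with rational coefficients. Then $F(\Z^n)$ is dense in $\R$. More precisely, there is an absolute constant $c>0$ such that for every $\gamma\in\R$ the inequality
$$
0<|F(\bx)-\gamma|\leq \exp\big(-(\log|\bx|)^c\big)
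$$
has infinitely many solutions $\bx\in\Z^n$.
\end{theorem}

\begin{theorem}\label{T:system}
Let $F_1,\ldots,F_R$ be linear combinations of the norm forms $N_1,\ldots,N_r$ with real algebraic coefficients, and let $\bF=(F_1,\ldots,F_R)$. Then $\bF(\Z^n)$ is dense in $\R^R$ if and only if the following two conditions hold:
\begin{enumerate}[(i)]
\item $\bF(\R^n)=\R^R$;
\item there is no non-zero $\lambda\in\R^R$ such that $\lambda_1F_1+\cdots+\lambda_RF_R$ has rational coefficients.
\end{enumerate}
\end{theorem}

\begin{remark}
Algebraicity serves only to ensure that the vector $\theta$ constructed in the proof has arbitrarily large good scales.
\end{remark}

\subsection{Further remarks and open problems}
We expect Theorem~\ref{T:system} to hold for arbitrary real coefficients, but for $R\geq 2$ we have not proved this. For $r\geq 3$, Khintchine's singular vectors \cite{Kh26} include $\theta\in\R^r$ with rationally independent coordinates and no large good scale. For these vectors one would have to treat exact linear equations between norms together with inequalities.

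It would also be of interest to obtain an asymptotic formula for the number of values of \eqref{E:two} in a fixed interval, or a power saving in Theorem~\ref{T:one}. Our argument requires $k$ to be large in Theorem~\ref{T:main}. The case $r=2$, $k=1$ is of the same nature as the twin prime problem.

\subsection{Notation and conventions}
We write $e(y):=e^{2\pi iy}$, $\norm{y}$ for the distance from $y\in\R$ to $\Z$, $|\bx|$ for the maximum norm of a vector, and $\norm{A}$ for the $\ell^2$ operator norm of a matrix. The symbol $\E$ denotes an average over a finite set, and $|E|$ denotes cardinality or Lebesgue measure. The parameter $X$ is always large, and
$$
L:=\log X,\qquad J:=\lfloor L^{1/25}\rfloor,\qquad Q:=\exp(L^{1/3}).
$$
We fix a smooth function $\psi\colon\R\to[0,\infty)$ with integral $1$ that is positive exactly on $(-2,2)$, and put $\widehat\psi(\tau):=\int\psi(y)e^{-i\tau y}\,dy$.

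\section{Key ingredients from number theory}
The results collected here are standard.

\subsection{Split primes}
Fix a Galois number field $M$. Implied constants in this subsection depend on $M$.

\begin{lemma}\label{L:block}
If $x$ is large and $0<\eta\leq 1$, then there is $x'\in[x,2x]$ such that $(x',(1+\eta)x']$ contains $\gg \eta x/\log x$ primes of $\P_M$.
\end{lemma}
\begin{proof}
By the prime ideal theorem, $(x,2x]$ contains $\gg x/\log x$ primes of $\P_M$. It is covered by at most $2/\eta$ intervals of the stated form.
\end{proof}

For $y>0$ and $p\in\P_M$, put
$$
g_y(p):=[M:\Q]\,\frac{\log p}{p}\,\psi\big(\log(p/y)\big).
$$

\begin{lemma}\label{L:VK}
If $X^{1/10}\leq y\leq X$ and $|\tau|\leq X^2$, then
$$
\sum_{p\in\P_M}g_y(p)\,p^{-i\tau}=y^{-i\tau}\,\widehat\psi(\tau)+O\big(\exp(-L^{1/4})\big).
$$
\end{lemma}
\begin{proof}
The Dedekind zeta function $\zeta_M$ has a Vinogradov--Korobov zero-free region \cite{Mi68, Co90}: there is $c_M>0$ such that every zero $\rho$ satisfies
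$$
\operatorname{Re}\rho\leq 1-c_M(\log u)^{-2/3}(\log\log u)^{-1/3}, \qquad u:=|\operatorname{Im}\rho|+10.
$$
Up to an error $O(y^{-1/3})$, our sum equals $\sum_{\mathfrak a}\Lambda(\mathfrak a)(N\mathfrak a)^{-1-i\tau}\psi(\log(N\mathfrak a/y))$, where $\mathfrak a$ runs over the ideals of $M$. The function $\Psi(z):=\int\psi(u)e^{zu}\,du$ decays rapidly in vertical strips, and by the explicit formula the last sum is
$$
y^{-i\tau}\Psi(-i\tau)-\sum_\rho y^{\rho-1-i\tau}\,\Psi(\rho-1-i\tau)+O(y^{-1/2}),
$$
where $\rho$ runs over the non-trivial zeros. There are $O(\log(|u|+2))$ zeros with $|\operatorname{Im}\rho-u|\leq 1$. So those with $|\operatorname{Im}\rho|\leq X^3$ contribute $O(L\exp(-L^{3/10}))$, and the others contribute $O(1/X)$.
\end{proof}

\subsection{Mean values and large values of Dirichlet polynomials}
The first two of the following estimates are \cite[Theorems~9.1 and~9.6]{IK04}, and the third is \cite[Lemma~8]{MR16}.

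\begin{theorem}\label{T:DP}
Let $T\geq 10$, let $D(\tau)=\sum_{m\leq N}c_m\,m^{-i\tau}$, and let $\CT\subset[-T,T]$ be a $1$-separated set.
\begin{enumerate}[(i)]
\item $\int_{-T}^T|D(\tau)|^2\,d\tau\ll (T+N)\sum_m|c_m|^2$.
\item $\sum_{\tau\in\CT}|D(\tau)|^2\ll (N+|\CT|\sqrt T)\log(2T)\sum_m|c_m|^2$.
\item Let $10\leq V\leq T$, $W\geq 1$, and let $\CV$ be a set of primes in $[V,2V]$. If $|\sum_{v\in\CV}v^{i\tau}|\geq 2V/W$ for every $\tau\in\CT$, then
$$
|\CT|\ll T^{2\log W/\log V}\,W^2\exp\Big(2\,\frac{\log T}{\log V}\log\log T\Big).
$$
\end{enumerate}
\end{theorem}

\section{A bound for twisted correlations}\label{S:twisted}
In this section implied constants are absolute. We are given an integer $\mu$, a number $P$, and a set $\CP$ of $\nu$ primes in $(P,2P]$, such that
\begin{equation}\label{E:setting}
10\leq\mu\leq J/2,\qquad \log(2P)\leq J,\qquad \nu\geq J^{5\mu}.
\end{equation}
Let $\CU_j$ be the set of products of $j$ distinct primes of $\CP$, and let $\CU:=\CU_\mu$. Let $\CK$ be the set of positive integers with no prime factor in $\CP$. We denote by $\CF$ the class of functions $F\colon\Z\to\C$ with $|F|\leq 1$ that are supported on the products $u\kappa$, $u\in\CU$, $\kappa\in\CK$, and for which $F(u\kappa)$ depends only on $\kappa$.

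\begin{theorem}\label{T:twisted}
Let $\beta\in\R$ satisfy $\norm{a\beta}\geq X^{-2/3}$ for all integers $1\leq a\leq Q$. Let $X^{9/10}\leq Y\leq X^2$, let $I\subset[1,Y]$ be an interval, and let $h$ be an integer with $|h|<P$. Then for all $F,G\in\CF$ we have
$$
\sum_{m\in I}F(m)\,G(m+h)\,e(\beta m)\ll YJ^{-\mu/20}.
$$
\end{theorem}

\begin{remarks}
$\bullet$ For bounded multiplicative functions and a fixed irrational $\beta$, Frantzikinakis and Host \cite[Corollary~1.4]{FH21} showed that such twisted correlations have logarithmic mean zero.

$\bullet$ The framework of the proof is not new. Tao \cite{Ta16} studied the pair $(m,m+h)$ through its dilates $(dm,dm+dh)$, Helfgott and Radziwi{\l}{\l} \cite{HR21} estimated the resulting operator by high traces, and Pilatte \cite{Pi23} worked with composite $d$. Padding $d$ with many extra primes is a device of \cite{OA26}, and weighted dilation graphs give savings of large powers of $\log X$ for untwisted shifted sums in \cite{Wa26, Hu26} and in works cited there. We use no result from these papers. The twist allows a much shorter argument: it removes all walks except those with $\sum\pm1/d_i=0$, and these can be counted directly.
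\end{remarks}

Until the end of Lemma~\ref{L:trace} we assume that $h\neq0$. Note that then no prime of $\CP$ divides $h$. Call $D\in\CU_J$ \emph{generic} if, for every $p\in\CP$, each non-zero residue class modulo $p$ contains at most $8^\mu$ divisors of $D$ that belong to $\CU$.

\begin{lemma}\label{L:generic}
Let $u,u'\in\CU$ be coprime. Among the $d\in\CU_{J-\mu}$ coprime to $uu'$, the proportion for which $du$ is not generic is at most $4J^{-2\mu}$.
\end{lemma}
\begin{proof}
Suppose that some non-zero class modulo $p\in\CP$ contains more than $8^\mu$ divisors of $du$ from $\CU$. Let $u_0$ be one of them. An integer with at most $3\mu$ prime factors has at most $8^\mu$ squarefree divisors. Hence the class contains such a divisor $u_1$ with a prime factor $q_1\nmid uu_0$, and also one, $u_2$, with a prime factor $q_2\nmid uu_0u_1$.

We count $d$ as an ordered tuple of primes, so that the prime factors of $du$ occupy $J$ positions. There are $\nu$ choices for $p$, and at most $J^{3\mu}$ choices for the sets of positions of $u_0,u_1,u_2$. We may take $q_1,q_2$ to be in the first eligible positions. Fix the primes in all other positions. Then the congruence $u_1\equiv u_0\pmod p$, which does not involve $q_2$, determines $q_1$ modulo $p$. After that, $u_2\equiv u_0\pmod p$ determines $q_2$ modulo $p$. As $p>P$, at most one pair $(q_1,q_2)$ is possible, out of at least $(\nu-2J)^2$. So the proportion is at most $\nu J^{3\mu}/(\nu-2J)^2\leq4J^{-2\mu}$.
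\end{proof}

Let $\CN$ be the set of integers $D\kappa$ with $D\in\CU_J$ generic and $\kappa\in\CK$. For $n\in\CN$ the two factors are unique, and we call them $D(n)$ and $\kappa(n)$. Put
$$
s:=J^2,\qquad H:=\lceil e^{J^2}\rceil.
$$
By \eqref{E:setting}, we have $D\leq H$ for $D\in\CU_J$, and $|h|d\leq H/2$ for $d\in\CU_{J-\mu}$. A \emph{walk} is a sequence $n_0,\ldots,n_{2s}\in\CN$ such that
$$
n_i=n_{i-1}+(-1)^{i-1}hd_i,\qquad d_i\in\CU_{J-\mu},\qquad d_i\mid n_{i-1}\qquad(1\leq i\leq 2s).
$$
It is \emph{balanced} if $\Theta:=\sum_{i=1}^{2s}(-1)^{i-1}/d_i$ is zero.

\begin{lemma}\label{L:walks}
At most $(2J^{12\mu/13})^{2s}$ balanced walks start at any given $n_0\in\CN$.
\end{lemma}
\begin{proof}
Write $D_i:=D(n_i)$, $u_i:=D_{i-1}/d_i$, and $w_i:=D_i/d_i$. Thus step $i$ discards the $\mu$ primes of $u_i$ and acquires the $\mu$ primes of $w_i$. The numbers $u_i$ and $w_i$ divide $n_{i-1}/d_i$ and $n_i/d_i$ respectively, which differ by $\pm h$. Therefore $(u_i,w_i)=1$. Once $n_0,\ldots,n_{i-1}$ are known, $n_i$ is determined by $u_i$, which has at most $J^\mu$ possible values.

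Call step $i$ of a balanced walk \emph{special} if it is of at least one of the following types:
\begin{enumerate}[(a)]
\item some prime $p\mid w_i$ divides $D_0\cdots D_{i-1}$;
\item some prime $p\mid d_i$ divides none of $d_{i+1},\ldots,d_{2s}$;
\item $i\geq 2$, and $u_i$ and $w_{i-1}$ share at least $\mu/2$ primes.
\end{enumerate}

We first show that, given $n_0,\ldots,n_{i-1}$, few values of $u_i$ can occur in a special step. In type (a) there are at most $2sJ$ choices for $p$. This prime divides $n_i$, but it does not divide $d_iu_i=D_{i-1}$, and so it does not divide $n_{i-1}$. The congruence
$$
u_i\,n_{i-1}\equiv(-1)^ihD_{i-1}\pmod p
$$
then puts $u_i$ in one non-zero class modulo $p$. Since $D_{i-1}$ is generic, at most $8^\mu$ values remain.

In type (b) there are at most $J$ choices for $p$, since $p\mid D_{i-1}$, and we have $p\nmid u_i$. Each $p/d_j$ is $p$-integral, and it vanishes modulo $p$ when $j>i$. Hence $p\Theta=0$ gives
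$$
(-1)^{i}\,u_i\,\frac{p}{D_{i-1}}\equiv\sum_{j<i}(-1)^{j-1}\frac p{d_j}\pmod p.
$$
As $p/D_{i-1}$ is a unit modulo $p$, again at most $8^\mu$ values remain. Type (c) allows at most $2^\mu J^{\mu/2}$ values. In all, a special step has at most
$$
(2J^3+J)\,8^\mu+2^\mu J^{\mu/2}\leq J^{2\mu/3}
$$
possibilities.

Next we show that many steps are special. Consider an index $1\leq i<2s$ such that step $i$ is not of type (b) and step $i+1$ is not of type (c). Since $u_{i+1}$ divides $D_i=d_iw_i$, more than $\mu/2$ primes $p$ divide both $u_{i+1}$ and $d_i$. Such a prime does not divide $D_{i+1}=d_{i+1}w_{i+1}$. But it divides $d_j$, and hence $D_j$, for some $j>i$. Let $j>i+1$ be minimal with $p\mid D_j$. Then $p\mid w_j$, so step $j$ is of type (a). The pair $(j,p)$ determines $i$, which is the last index below $j$ with $p\mid D_i$. As $w_j$ has $\mu$ prime factors, the number of indices $i$ under consideration is at most twice the number of steps of type (a).

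It follows that $2s-1$ is at most four times the number of special steps. There are at most $2^{2s}$ choices for the set of special steps, so the number of balanced walks from $n_0$ is at most
$$
2^{2s}\,J^{2s\mu-\mu(2s-1)/12}\leq(2J^{12\mu/13})^{2s}.\qedhere
$$
\end{proof}

For $n,n'\in\CN$ we define
$$
A(n,n'):=\frac{H}{H-|h|d}\;e(\beta n/d)
$$
if $n'=n+hd$ with $d\in\CU_{J-\mu}$, $d\mid n$, and $n/d\in I$. Otherwise we put $A(n,n'):=0$. For $z\in\Z$, let $A_z$ be the restriction of this matrix to $n,n'\in(z,z+H]$.

\begin{lemma}\label{L:trace}
We have $\sum_{z\in\Z}\norm{A_z}^{2s}\leq 2YH^2\,(4J^{12\mu/13})^{2s}$.
\end{lemma}
\begin{proof}
We bound $\norm{A_z}^{2s}$ by the trace of $(A_zA_z^*)^s$, expand, and sum over $z$. Let $i^*$ be the even one of the indices $i-1,i$. The result is a sum over the walks with $n_{2s}=n_0$ and $n_{i^*}/d_i\in I$ for all $i$. These have $1\leq n_0\leq YH$. The differences $n_i-n_0$ depend only on $\mathbf d=(d_1,\ldots,d_{2s})$, and hence so does the number of intervals $(z,z+H]$ containing the walk. The phase of the walk is $e(\beta\sum_i(-1)^{i-1}n_{i^*}/d_i)$. So its total contribution has the form
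$$
c(\mathbf d)\,e(\beta\Theta n_0),\qquad |c(\mathbf d)|\leq2^{2s}H.
$$
By Lemma~\ref{L:walks}, the balanced walks contribute at most $YH^2(4J^{12\mu/13})^{2s}$. It remains to show that the others contribute at most $Y$.

Fix $\mathbf d$ with $\Theta\neq0$, and fix the values $D_i=D(n_i)$ for $0\leq i<2s$. There are at most $H^{4s}$ choices for these data. Let $\Delta\leq H^{2s}$ be the least common multiple of the $D_i$. If some walk has these data, then the integers $n_0$ that give such a walk are described by three conditions:
\begin{itemize}
\item $n_0$ lies in a certain subinterval of $[1,YH]$;
\item $n_0$ lies in a certain set of classes modulo $\Delta^2$;
\item for each $p\in\CP$ with $p\nmid\Delta$, $n_0$ avoids a set $\Omega_p$ of at most $2s$ classes modulo $p$.
\end{itemize}
For a set $S$ of such primes, let $q_S$ be their product, and let $\chi_S$ be the indicator of the event that $n_0\in\Omega_p$ for all $p\in S$. Put $b:=J^6$. By the Bonferroni inequalities, the indicator of the third condition differs from $\sum_{|S|<b}(-1)^{|S|}\chi_S$ by at most $\sum_{|S|=b}\chi_S$. For $|S|\leq b$ we have $q_S\leq e^{J^7}\leq Y$, and in particular there are at most $e^{J^7}$ such sets.

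For $|S|<b$ we split the sum over $n_0$ into classes modulo $\Delta^2q_S\leq e^{2J^7}$. The number $\Theta\Delta^2q_S$ is a non-zero integer of absolute value at most $Q$. By the hypothesis on $\beta$, each class gives a geometric sum of size at most $X^{2/3}$. These terms therefore contribute at most $e^{3J^7}X^{2/3}$. Since $\sum_{p\in\CP}1/p\leq1$, the remainder is at most
$$
\sum_{|S|=b}2YH\prod_{p\in S}\frac{2s}p\leq2YH\,\frac{(2s)^b}{b!}\leq2YHe^{-J^6}.
$$
Finally we multiply by $H^{4s}\cdot2^{2s}H\leq e^{6J^4}$. Since $J^7\leq L^{7/25}$ and $Y\geq X^{9/10}$, the total is $o(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:twisted}]
Let $\Sigma$ be the sum to be estimated. If $h=0$, then we use that $FG\in\CF$ and $|\CU|\leq P^\mu$. The Cauchy--Schwarz inequality in $\kappa$ gives
$$
|\Sigma|^2\leq\frac Y{P^\mu}\sum_{u,u'\in\CU}\Big|\sum_{\kappa\in\N:\ \kappa u,\kappa u'\in I}e\big(\beta(u-u')\kappa\big)\Big|\leq\frac Y{P^\mu}\big(Y+P^{2\mu}X^{2/3}\big)\ll\frac{Y^2}{P^\mu},
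$$
which is more than enough.

Suppose now that $h\neq0$. For $n\in\CN$, let $\tilde F(n)$ be the common value of $F(u\kappa(n))$, $u\in\CU$, if $\kappa(n)\leq2Y/P^\mu$, and let $\tilde F(n):=0$ otherwise. Define $\tilde G$ in the same way. The pair $n,n+hd$ lies in exactly $H-|h|d$ of the intervals $(z,z+H]$. Writing $n=dm$, we get
\begin{equation}\label{E:lift}
\sum_z\sum_{n,n'}\tilde F(n)A_z(n,n')\tilde G(n')=H\sum_{m\in I}\ell(m)\,F(m)\,G(m+h)\,e(\beta m),
\end{equation}
where $\ell(m)$ is the number of $d\in\CU_{J-\mu}$ with $dm,\,d(m+h)\in\CN$. If $F(m)G(m+h)\neq0$, then $m=u\kappa$ and $m+h=u'\kappa'$ with $\kappa,\kappa'\in\CK$ and coprime $u,u'\in\CU$. In this case Lemma~\ref{L:generic} gives
$$
\ell(m)=B\,\big(1+O(J^{-2\mu})\big),\qquad B:=\binom{\nu-2\mu}{J-\mu}.
$$
So the right side of \eqref{E:lift} is $HB\,(\Sigma+O(YJ^{-2\mu}))$.

Let $\rho_z$ be the sum of $\frac12(|\tilde F(n)|^2+|\tilde G(n)|^2)$ over $n\in\CN\cap(z,z+H]$. Then
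$$
\rho_z\leq H,\qquad\sum_z\rho_z\leq\Xi:=H\binom\nu J\frac{2Y}{P^\mu},\qquad \Xi\geq 2Y.
$$
By H\"older's inequality and Lemma~\ref{L:trace}, the left side of \eqref{E:lift} is at most
$$
\sum_z\norm{A_z}\rho_z\leq\Big(H\sum_z\norm{A_z}^{2s}\Big)^{\frac1{2s}}\,\Xi^{1-\frac1{2s}}\leq4J^{12\mu/13}H^{\frac3{2s}}\,\Xi\ll J^{12\mu/13}\,\Xi.
$$
Moreover, by \eqref{E:setting} and $\nu\leq P$,
$$
\frac1B\binom\nu J\leq\frac{\nu^J}{(\nu-2J)^{J-\mu}}\cdot\frac{(J-\mu)!}{J!}\leq2\Big(\frac{2P}J\Big)^\mu.
$$
We conclude that $\Sigma\ll Y2^\mu J^{-\mu/13}+YJ^{-2\mu}\ll YJ^{-\mu/20}$.
\end{proof}

\section{Kronecker's theorem with products of split primes}
We now prove Theorem~\ref{T:main}. Implied constants may depend on $r,M,\theta,\gamma$, but not on $X$ or $k$.

\medskip

\noindent{\bf Working Assumptions.} Define $C_r,\ldots,C_1$, in this order, and then $C$ and $\sigma$, by
$$
C_j:=5(C_{j+1}+\cdots+C_r)+100r,\qquad C:=C_1+\cdots+C_r,\qquad\sigma:=\frac1{10^4\,C}.
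$$
We take $c:=\sigma/4$, so that $4/\sigma\leq k\leq L^\sigma$. Put
$$
Z:=L^{\sigma k},\qquad T:=XZ.
$$
Then $L^4\leq Z\leq\exp(L^{2\sigma})$. By Lemma~\ref{L:block}, we can fix $P\in[L^k,2L^k]$ such that the set $\CP:=\P_M\cap(P,(1+1/k)P]$ has $\nu\gg P/(k^2\log L)$ elements. Note that $P\geq Z^{10C}$. Every integer $\mu\in[k/2,k]$ satisfies \eqref{E:setting}, and with the notation of Section~\ref{S:twisted} we have
\begin{equation}\label{E:U}
\CU\subset[P^\mu,eP^\mu],\qquad\frac{P^\mu}{|\CU|}\leq\Big(\frac{\mu P}\nu\Big)^\mu\leq Z^4,\qquad J^{-\mu/20}\leq L^{-k/1200}\leq Z^{-8C}.
\end{equation}

\subsection{A second moment estimate}\label{SS:moment}
Suppose that we are given an integer $\mu\in[k/2,k]$, numbers $V$ and $Y$, and a set of primes $\CV$, such that
\begin{equation}\label{E:data}
Z^{100}\leq V\leq2Z^C,\qquad1\leq T/Y\leq Z^C,\qquad\CV\subset(V,2V],\qquad|\CV|\geq V/Z^2.
\end{equation}
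Let $y_1:=X^{1/10}$ and $y_2:=Y/(P^\mu y_1)=X^{9/10+o(1)}$. Define
$$
f(a):=\frac1{|\CU|}\sum_{\substack{a=up_1p_2\\ u\in\CU,\ p_1,p_2\in\P_M}}g_{y_1}(p_1)\,g_{y_2}(p_2),
$$
so that $f$ vanishes at non-integers. The sum has at most one non-zero term. If $f(a)\neq0$, then $a\asymp Y$, and $a$ is a product of $\mu+2$ distinct primes of $\P_M$, all greater than $P$. By \eqref{E:U} and Lemma~\ref{L:VK},
\begin{equation}\label{E:f}
0\leq f(a)\leq Z^5/Y,\qquad\sum_af(a)\ll1.
\end{equation}
For $v=1$ and for $v\in\CV$, the function $m\mapsto YZ^{-5}f(m/v)$ belongs to $\CF$, because $v<P$.

For $x>0$ we put
$$
S(x):=\E_{v\in\CV}\sum_af(a)\,T\psi\Big(T\log\frac{vx}a\Big),\qquad S_0(x):=\E_{v\in\CV}\,\E_{u\in\CU}\,(\psi*\psi)\Big(\log\frac{vx}{uy_1y_2}\Big).
$$
The first function counts the $v$ for which $vx$ is very close to the support of $f$, and the second is its expected value. Both are supported on $x\asymp Y/V$. Since $\psi*\psi>0$ on $(-4,4)$, there is an absolute constant $c_0>0$ such that
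\begin{equation}\label{E:S0}
S_0(x)\geq2c_0\qquad\text{for }x\in[Y/V,2Y/V].
\end{equation}

\begin{proposition}\label{P:moment}
Assume \eqref{E:data}, and let
$$
\mathcal I(\xi):=\int_0^\infty\big(S(x)-S_0(x)\big)^2\,e(\xi x)\,\frac{dx}x.
$$
\begin{enumerate}[(i)]
\item We have $\mathcal I(0)\ll Z^5\,(T/Y)\,V^{-1/5}$.
\item If $|\xi|\leq Z^C$ and $\norm{a\xi/q}\geq X^{-2/3}$ for all integers $1\leq a,q\leq Q$, then $\mathcal I(\xi)\ll Z^{-3C}$.
\end{enumerate}
\end{proposition}

\begin{remark}
Part (i) is a simple case of the argument of \cite{MR16}. Expanding a square over a short prime variable, as we do in part (ii), is the idea behind K\'atai's orthogonality criterion \cite{Ka86}.
\end{remark}

\begin{proof}
$(i)$ Put $D_\CV(\tau):=\E_{v\in\CV}v^{i\tau}$, $D_\CU(\tau):=\E_{u\in\CU}u^{-i\tau}$, and $W_l(\tau):=\sum_pg_{y_l}(p)p^{-i\tau}$ for $l=1,2$. As functions of $\log x$, $S$ and $S_0$ have the Fourier transforms
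$$
\widehat\psi(\tau/T)\,(D_\CV D_\CU W_1W_2)(\tau)\qquad\text{and}\qquad(y_1y_2)^{-i\tau}\,\widehat\psi(\tau)^2\,(D_\CV D_\CU)(\tau).
$$
By Plancherel's theorem, we have to estimate the integral of the squared modulus of their difference. Let $T_0:=\exp(L^{1/5})$ and $T_1:=X^{11/10}$. Since $T_0\geq V$, any contribution $O(1/T_0)$ is acceptable.

For $|\tau|\leq T_0$, the difference is $O(\exp(-L^{1/4}))$ by Lemma~\ref{L:VK}, which is acceptable. As $\widehat\psi$ decays rapidly, so are the contribution of the second transform on $|\tau|\geq T_0$ and that of the first on $|\tau|\geq T_1$. We are left with the first transform on $T_0\leq|\tau|\leq T_1$.

By Theorem~\ref{T:DP}(i), applied on dyadic ranges, and by \eqref{E:f}, the part where $|D_\CV(\tau)|<V^{-1/10}$ contributes at most
$$
V^{-1/5}\int|\widehat\psi(\tau/T)|^2\,\Big|\sum_af(a)a^{-i\tau}\Big|^2d\tau\ll V^{-1/5}\,T\sum_af(a)^2\ll Z^5\,(T/Y)\,V^{-1/5}.
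$$
The remaining part contributes $\ll\sum_{\tau\in\CT}|W_1(\tau)W_2(\tau)|^2$ for some $1$-separated set $\CT$ on which $T_0\leq|\tau|\leq T_1$ and $|D_\CV(\tau)|\geq V^{-1/10}$. On this set $|\sum_{v\in\CV}v^{i\tau}|\geq V^{9/10}Z^{-2}\geq2V^{7/8}$. Since $\log V\geq400\log L$, Theorem~\ref{T:DP}(iii) gives
$$
|\CT|\ll T_1^{1/4}\,V^{1/4}\,T_1^{1/100}\ll X^{0.29}.
$$
Hence $|\CT|\sqrt{T_1}\ll y_2$, and Theorem~\ref{T:DP}(ii) gives $\sum_{\tau\in\CT}|W_2(\tau)|^2\ll L^2$. By Lemma~\ref{L:VK} we have $W_1\ll1/T_0$ on $\CT$. So this part is $O(L^2/T_0^2)$, which is acceptable.

\smallskip

$(ii)$ We expand the square and estimate the three terms. As $|\xi|\geq X^{-2/3}$, integration by parts shows that the term with $S_0^2$ is $\ll V/(|\xi|Y)\ll X^{-1/4}$.

In the term with $SS_0$, we substitute $x=ae^{y/T}/v$ and obtain
$$
\int SS_0\,e(\xi x)\,\frac{dx}x=\E_{v\in\CV}\int\psi(y)\sum_af(a)\,e(\xi a/v)\,\phi(a)\,dy,
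$$
where $\phi(a):=S_0(ae^{y/T}/v)\,e(\xi a(e^{y/T}-1)/v)$. Because $Y\leq T$, the supremum and the total variation of $\phi$ on the range $a\asymp Y$ are $O(1+|\xi|)$. We sum by parts and apply Theorem~\ref{T:twisted} with $h=0$, $\beta=\xi/v$, and $G$ the indicator of $\CU\CK$. By \eqref{E:U}, this term is $\ll Z^C\cdot Z^5\cdot Z^{-8C}$.

In the term with $S^2$, we use the variables $v,a$ in the first factor and $v',a'$ in the second, and make the same substitution. Writing $m=av'$ and $m+h=a'v$, we obtain
$$
\int S^2\,e(\xi x)\,\frac{dx}x=T\;\E_{v,v'\in\CV}\int\psi(y)\sum_{h\in\Z}\sum_mf\Big(\frac m{v'}\Big)f\Big(\frac{m+h}v\Big)\,e\Big(\frac{\xi m}{vv'}\Big)\,\phi_h(m)\,dy,
$$
where
$$
\phi_h(m):=\psi\Big(y-T\log\Big(1+\frac hm\Big)\Big)\,e\Big(\frac{\xi m(e^{y/T}-1)}{vv'}\Big).
$$
The non-zero terms have $m\asymp YV$ and $|h|\ll YV/T\leq V$. In particular $|h|<P$. Since $\log(1+h/m)$ is monotonic in $m$, the supremum and the total variation of $\phi_h$ on this range are $O(1+|\xi|)$. For each $h$ we sum by parts and apply Theorem~\ref{T:twisted} with $\beta=\xi/(vv')$ and with a constant multiple of $YV$ in place of $Y$. So this term is
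$$
\ll T\cdot V\cdot Z^C\cdot(Z^5/Y)^2\cdot YV\cdot Z^{-8C}\ll Z^{10-4C}\leq Z^{-3C}.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
We impose the $r$ inequalities successively. Bohr sets, and dilations that preserve them, were used for correlations along Beatty sequences in \cite{CHRST, TW23}.

By Lemma~\ref{L:block}, for $j=1,\ldots,r$ there is $V_j\in[Z^{C_j},2Z^{C_j}]$ such that
$$
\CV_j:=\P_M\cap(V_j,(1+1/Z)V_j]
$$
has at least $V_j/Z^2$ elements. These sets are pairwise disjoint and lie below $P$. Put
$$
X_0:=\frac X{V_1\cdots V_r},\qquad\varepsilon_j:=\frac1{V_{j+1}\cdots V_r},\qquad\omega_j:=\frac{\gamma_j}{\theta_jX},
$$
where $\varepsilon_r=1$. By the definition of $C_j$,
\begin{equation}\label{E:eps}
\varepsilon_j^{-1}\ll Z^{C_j/5-20r}.
\end{equation}

Let $E_0:=[X_0,(1+1/Z)X_0]$. Given $v_1\in\CV_1,\ldots,v_j\in\CV_j$, write $q_i:=v_1\cdots v_i$, with $q_0:=1$. Let $E_j$ be the set of $t\in E_0$ with the following property: for each $1\leq i\leq j$ there is a product $b_i$ of $k-(r-i)$ distinct primes of $\P_M$, all greater than $P$, such that
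\begin{equation}\label{E:ratio}
\Big|\log\frac{q_it\theta_i}{b_i}-\omega_i\Big|\leq\frac2T.
\end{equation}
We claim that $v_1,\ldots,v_r$ can be chosen in turn so that
\begin{equation}\label{E:claim}
|E_j|\geq Z^{-7j-1}\,\varepsilon_1\cdots\varepsilon_j\,X_0,\qquad j=0,\ldots,r.
\end{equation}

This holds for $j=0$. Let $j\geq1$, and suppose that $v_1,\ldots,v_{j-1}$ have been chosen. Put $\lambda:=q_{j-1}\theta_je^{-\omega_j}$. We use Section~\ref{SS:moment} with
$$
\mu:=k-2-(r-j),\qquad V:=V_j,\qquad\CV:=\CV_j,\qquad Y:=\lambda X_0V_j.
$$
Then $T/Y\asymp Z/\varepsilon_j$, so \eqref{E:data} holds by \eqref{E:eps}. By \eqref{E:S0}, we have $S_0(\lambda t)\geq2c_0$ for $t\in E_0$.

The set $E_{j-1}$ lies in a Bohr set. Indeed, for $t\in E_{j-1}$ and $i<j$ we have $q_it\theta_i\asymp\varepsilon_iX$, so \eqref{E:ratio} gives $\norm{q_it\theta_i}\ll\varepsilon_i$. Let $H_i:=\lfloor1/(Z\varepsilon_i)\rfloor$. Then $1\leq H_i\leq Z^{C_i/5}$ and $\norm{q_it\theta_i}\leq1/(2H_i)$. The product of Fej\'er kernels
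$$
\Phi(t):=\prod_{i<j}\ \sum_{|h_i|<H_i}\Big(1-\frac{|h_i|}{H_i}\Big)e(h_iq_i\theta_it)
$$
is therefore non-negative on $\R$ and $\gg\prod_{i<j}(Z\varepsilon_i)^{-1}$ on $E_{j-1}$. Its constant coefficient is $1$, and the sum of all its coefficients is at most $Z^{C}$.

In the variable $x=\lambda t$, the other terms of $\Phi$ have the frequencies
$$
\xi=e^{\omega_j}\xi',\qquad\xi':=\frac1{q_{j-1}\theta_j}\sum_{i<j}h_iq_i\theta_i,\qquad(h_1,\ldots,h_{j-1})\neq0.
$$
We check that they satisfy the hypotheses of Proposition~\ref{P:moment}(ii). Clearly $|\xi|\leq Z^C$. Let $1\leq a,q\leq Q$, and let $l$ be an integer nearest to $a\xi'/q$. Then
$$
\norm{a\xi'/q}=\frac1{qq_{j-1}\theta_j}\,\Big|\sum_{i<j}ah_iq_i\,\theta_i-lqq_{j-1}\,\theta_j\Big|.
$$
The integer coefficients on the right are not all zero, and their size is at most $Q^2Z^{3C}\leq\exp(\sqrt L)$. As $X$ is a good scale, it follows that $\norm{a\xi'/q}\geq X^{-1/2-o(1)}$. Also $|a(\xi-\xi')/q|\leq X^{-1+o(1)}$, and so $\norm{a\xi/q}\geq X^{-2/3}$.

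Both parts of Proposition~\ref{P:moment}, together with \eqref{E:eps}, now give
$$
\int_0^\infty\Phi(t)\,\big(S(\lambda t)-S_0(\lambda t)\big)^2\,\frac{dt}t\ll Z^6\varepsilon_j^{-1}V_j^{-1/5}+Z^{-2C}\ll Z^{-14r}.
$$
Hence the set of $t\in E_{j-1}$ with $S(\lambda t)<c_0$ has measure $\ll Z^{-13r}\varepsilon_1\cdots\varepsilon_{j-1}X_0$. By \eqref{E:claim} for $j-1$, this is less than $|E_{j-1}|/2$.

Consider $t\in E_{j-1}$ with $S(\lambda t)\geq c_0$. For each $v$, the sum over $a$ in the definition of $S(\lambda t)$ has $O(1)$ non-zero terms, because $Y\leq T$. By \eqref{E:f}, each of them is $\ll Z^5T/Y\ll Z^6/\varepsilon_j$. So for a proportion $\gg\varepsilon_jZ^{-6}$ of the primes $v\in\CV_j$ there is $a$ with $f(a)\neq0$ and $|\log(v\lambda t/a)|\leq2/T$. This is \eqref{E:ratio} for $i=j$, with $v_j=v$ and $b_j=a$. By Fubini's theorem, some choice of $v_j\in\CV_j$ gives $|E_j|\gg\varepsilon_jZ^{-6}|E_{j-1}|$. This proves \eqref{E:claim}.

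In particular $E_r$ is not empty. Take $t_0\in E_r$, with corresponding integers $b_1,\ldots,b_r$, and put
$$
t:=q_rt_0,\qquad a_i:=b_i\,v_{i+1}\cdots v_r.
$$
Each $a_i$ is a product of $k$ distinct primes of $\P_M$, and $X\leq t\leq(1+1/Z)^{r+1}X$. Moreover $t\theta_i/a_i=q_it_0\theta_i/b_i$. Hence \eqref{E:ratio} gives
$$
t\theta_i-a_i=t\theta_i\,\big(\omega_i+O(1/T)\big)=\gamma_i+O(1/Z).
$$
For large $X$ the error is at most $Z^{-1/4}=L^{-ck}$, and Theorem~\ref{T:main} follows.\qed

\section{Values of norm forms}
It remains to deduce Theorems~\ref{T:one} and \ref{T:system}.

\subsection{Products of split primes are norms}
The range of a norm form on real points is $\R$ if the field has a real embedding, and $[0,\infty)$ otherwise.

\begin{lemma}\label{L:norms}
Let $N_1,\ldots,N_r$ be norm forms, and for each $i$ fix a sign that $N_i$ takes at real points. Then there are a Galois number field $M$ and non-zero rationals $\rho_1,\ldots,\rho_r$ with these signs, such that the following holds. For every $i$ and every product $a$ of primes of $\P_M$, we have $\rho_ia=N_i(\bx)$ for an integer vector $\bx$ with $|\bx|\ll a$.
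\end{lemma}
\begin{proof}
Let $M$ be a Galois field that contains the narrow Hilbert class fields of all the fields involved. Fix $i$, and let $K$ and $e_1,\ldots,e_d$ be the field and the basis that define $N_i$. If $p\in\P_M$, then a prime ideal of $K$ above $p$ has norm $p$ and splits completely in the narrow Hilbert class field of $K$. So it has a totally positive generator. Hence $a=N_{K/\Q}(\zeta)$ for some $\zeta\in\mathcal O_K$. By Dirichlet's unit theorem, after multiplying by a unit of norm $1$ we may assume that all conjugates of $\zeta$ are $O(a^{1/d})$.

Fix $\zeta_0\in K^\times$ whose norm $\rho_i$ has the required sign. After multiplying $\zeta_0$ by a positive integer, we may assume that $\zeta_0\mathcal O_K\subset\Z e_1+\cdots+\Z e_d$. The coordinates of $\zeta_0\zeta$ give $\bx$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:one}}
Write $F=\sum_i\alpha_iN_i$, where we may assume that all $\alpha_i$ are non-zero. Let $I_+$ and $I_-$ be the sets of indices $i$ for which $\alpha_iN_i$ takes a positive value and a negative value respectively. Both sets are non-empty, and every index lies in one of them. If $\alpha_i/\alpha_j$ were rational for all $i\in I_+$ and $j\in I_-$, then all ratios would be rational, contrary to our hypothesis. So after relabelling we may assume that $1\in I_+$, $2\in I_-$, and $\alpha_1/\alpha_2$ is irrational.

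Apply Lemma~\ref{L:norms} to $N_1,N_2$, with the signs for which $\lambda_1:=\alpha_1\rho_1$ and $\lambda_2:=-\alpha_2\rho_2$ are positive. By the remarks after Definition~\ref{D:good}, $\theta:=(1/\lambda_1,1/\lambda_2)$ has arbitrarily large good scales $X$. At these scales we apply Theorem~\ref{T:main} with $c=c(2)$, $k=\lfloor L^c\rfloor$, and the shifts $(-\gamma/\lambda_1,0)$. We obtain products $a_1,a_2\asymp X$ of primes of $\P_M$ with
$$
|\lambda_1a_1-\lambda_2a_2-\gamma|\leq(\lambda_1+\lambda_2)L^{-ck}\leq\exp(-2L^c).
$$
Setting the variables of $N_3,\ldots,N_r$ equal to zero, we have $\lambda_1a_1-\lambda_2a_2=F(\bx)$ for some $\bx\in\Z^n$ with $|\bx|\ll X$. In particular $(\log|\bx|)^c\leq2L^c$. As $X\to\infty$ we get infinitely many pairs $(a_1,a_2)$. At most one of them has $F(\bx)=\gamma$, because $\lambda_1/\lambda_2$ is irrational.\qed

\subsection{Proof of Theorem~\ref{T:system}}
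Write $\bF=\Lambda\circ(N_1,\ldots,N_r)$, where $\Lambda$ is an $R\times r$ matrix. Let $\CC\subset\R^r$ be the product of the real ranges of the $N_i$. It is a convex cone with non-empty interior, and $\bF(\R^n)=\Lambda\CC$.

Suppose that $\bF(\Z^n)$ is dense. Then $\Lambda\CC$ is convex and dense, which gives (i). If (ii) failed, then $\bF(\Z^n)$ would lie in a discrete family of parallel hyperplanes. So (ii) holds as well.

Conversely, assume (i) and (ii). Take $y$ in the interior of $\CC$, and take $y'\in\CC$ with $\Lambda y'=-\Lambda y$. Then $y+y'$ lies in $\ker\Lambda$ and in the interior of $\CC$. By (ii), the row space of $\Lambda$ contains no non-zero rational vector. Equivalently, $\ker\Lambda$ lies in no rational hyperplane.

Let $K_0$ be the real number field generated by the entries of $\Lambda$, and let $w^{(1)},\ldots,w^{(m)}\in K_0^r$ be a basis of $\ker\Lambda$. Choose real algebraic numbers $\zeta_1,\ldots,\zeta_m$ that are linearly independent over $K_0$. After multiplying them by suitable non-zero rationals, we may assume that $w:=\sum_l\zeta_lw^{(l)}$ lies in the interior of $\CC$. If $h\in\Z^r$ and $h\cdot w=0$, then $h\cdot w^{(l)}=0$ for all $l$, and so $h=0$. Thus $w_1,\ldots,w_r$ are algebraic and linearly independent over $\Q$.

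Apply Lemma~\ref{L:norms} with the signs of the $w_i$, and put $\theta_i:=w_i/\rho_i>0$. Every large $X$ is a good scale for $\theta$. Given $z\in\R^r$, we apply Theorem~\ref{T:main} with $\gamma_i:=-z_i/\rho_i$ and a fixed $k\geq1/c(r)$. This gives $t\in\R$ and integer vectors $\bx_1,\ldots,\bx_r$ with
$$
N_i(\bx_i)=\rho_ia_i=tw_i+z_i+o(1)\qquad(X\to\infty).
$$
Since $\Lambda w=0$, we get $\bF(\bx_1,\ldots,\bx_r)=\Lambda z+o(1)$. By (i) the map $\Lambda$ is onto, so $\bF(\Z^n)$ is dense in $\R^R$.\qed

\end{document}
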